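\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Fo}{{F_\bullet}}
\newcommand{\Eo}{{E_\bullet}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\fJ}{\mathfrak{J}}
\newcommand{\fH}{\mathfrak{H}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sU}{\mathsf{U}}
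\newcommand{\sV}{\mathsf{V}}
\newcommand{\sW}{\mathsf{W}}
\newcommand{\brho}{\boldsymbol{\rho}}
\newcommand{\bkappa}{\tilde{\boldsymbol{\kappa}}}
\newcommand{\blambda}{\boldsymbol{\lambda}}
\newcommand{\bOmega}{\boldsymbol{\Omega}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\UU}{\mathrm{U}}
\newcommand{\jac}[2]{\left(\frac{#1}{#2}\right)}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\cInd}{cInd}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Jord}{Jord}

\begin{document}

\title[Endoscopic classification of supercuspidal representations]{Endoscopic classification of supercuspidal representations of classical groups in odd residual characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a unitary, symplectic or orthogonal group over a $p$-adic field with $p$ odd. For every supercuspidal representation of $G$, we compute its transfer to the general linear group from its cuspidal type. We make no regularity or tameness assumption, $G$ need not be quasi-split, and no unramified twist is left undetermined. The answer is a reduction to depth zero, twisted by amending characters of order dividing four, for which we give closed formulas. This contains Tam's result on very cuspidal representations of unramified unitary groups, and removes the ambiguity in the result of Blondel, Henniart and Stevens on symplectic groups.
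\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A supercuspidal representation of a $p$-adic classical group has a cuspidal type, from which it is constructed, and a Langlands parameter, which determines its packet. Tam \cite{Tam18} related the two for the very cuspidal representations of unramified quasi-split unitary groups. We relate them for all supercuspidal representations of unitary, symplectic and orthogonal groups, assuming only that $p$ is odd.

\subsection{Endoscopic classification}

Let $\Fo$ be a $p$-adic field with $p$ odd, and let $F/\Fo$ be an extension of degree at most $2$. Let $(V,h)$ be a non-degenerate $\epsilon$-Hermitian space of dimension $n$ over $F$, where $\epsilon=\pm1$, and let $G=\UU(V)$ be its full isometry group. We exclude the split group $\mathrm O_2$. Put $\hat n=n+1$ if $G$ is symplectic, $\hat n=n-1$ if $G$ is odd orthogonal, and $\hat n=n$ otherwise. Supercuspidal representations are irreducible, and \emph{self-dual} means conjugate-self-dual when the field involution is non-trivial.

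Let $\pi$ be a supercuspidal representation of $G$ and $\tilde\pi$ a self-dual supercuspidal representation of some $\GL_k(F)$. Write $k=\deg\tilde\pi$. The normalized induced representation $\tilde\pi|\det|^s\rtimes\pi$ is reducible for at most one real $s>0$ \cite{Sil80}. We let $r(\tilde\pi,\pi)$ be this number, or $0$ if there is none, and put
$$\Jord(\pi)=\{(\tilde\pi,a):\ a\in\mathbb Z_{\geq1},\ 2r(\tilde\pi,\pi)-1-a\in2\mathbb Z_{\geq0}\}.$$
We use the endoscopic classification \cite{Art13,Mok15} through the following theorem of M{\oe}glin \cite{Moe07,Moe14}. See also \cite{Xu17}, which includes the full even orthogonal groups, and \cite{MR18} for groups that are not quasi-split.

\begin{thm}[M{\oe}glin]\label{moeglin}
The parameter of $\pi$, viewed as a representation of $\mathcal W_F\times\mathrm{SU}_2$, is
$$\tilde\phi_\pi=\bigoplus_{(\tilde\pi,a)\in\Jord(\pi)}\phi_{\tilde\pi}\boxtimes\mathrm{Sym}^{a-1},$$
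where $\phi_{\tilde\pi}$ is the parameter of $\tilde\pi$. In particular $\sum_{(\tilde\pi,a)\in\Jord(\pi)}a\deg\tilde\pi=\hat n$.
\end{thm}

Thus $\Jord(\pi)$ determines the packet of $\pi$ and its transfer to $\GL_{\hat n}(F)$. For a unitary group this transfer is the standard base change.

\subsection{Supercuspidal representations}

By Stevens \cite{Ste08}, $\pi$ contains a cuspidal type $(J,\kappa\otimes\tau)$. It is built on a semisimple element $\beta=\sum_{i\in I}\beta_i$ of the Lie algebra of $G$, with a corresponding orthogonal decomposition $V=\bigoplus_{i\in I}V_i$. Each $E_i=F[\beta_i]$ is a field with involution. The centralizer of $\beta$ is $\prod_iG_i$, where $G_i$ is the isometry group of a form on the $E_i$-space $V_i$. We take for $\kappa$ the beta-extension whose determinant has $p$-power order. The representation $\tau=\boxtimes_i\tau_i$ is a depth zero cuspidal type for $\prod_iG_i$.

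The semisimple character in $\kappa$ gives, for each $i$, an explicit injection $\rho\mapsto\tilde\pi_i(\rho)$ from the depth zero supercuspidal representations of $\GL_m(E_i)$ to the supercuspidal representations of $\GL_{m[E_i:F]}(F)$. It is defined in Section \ref{sec:GL}. In Definition \ref{def:amend} we write down two \emph{amending characters}. The first, $\nu_i$, has order at most $2$ and is a character of the finite group on which $\tau_i$ lives. The second, $\tilde\nu_i$, is a tamely ramified character of $E_i^\times$ of order dividing $4$. We write $\rho\tilde\nu_i$ for $\rho\otimes(\tilde\nu_i\circ\det)$.

\begin{thm}\label{main}
Let $\pi$ be any supercuspidal representation of $G$. For $i\in I$, let $\pi_i$ be the depth zero supercuspidal representation of $G_i$ induced from $\tau_i\otimes\nu_i$. Then
$$r(\tilde\pi_i(\rho\tilde\nu_i),\pi)=r(\rho,\pi_i)$$
for every self-dual depth zero supercuspidal representation $\rho$ of $\GL_m(E_i)$, and
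$$\Jord(\pi)=\bigsqcup_{i\in I}\big\{(\tilde\pi_i(\rho\tilde\nu_i),a):\ (\rho,a)\in\Jord(\pi_i)\big\}.$$
\end{thm}

This combines Theorems \ref{thm:red} and \ref{thm:jord}. The sets $\Jord(\pi_i)$ are determined in Section \ref{sec:zero}, again without ambiguity. The amending characters are read off from $\dim_{E_i}V_i$, a discriminant formed from the characteristic polynomial of $\beta$, and the sign of the trace of $\kappa$ at a reflection.

The main theorem of \cite{Tam18} concerns the case in which $F/\Fo$ is quadratic unramified, $G$ is quasi-split, every $E_i/F$ is unramified, every $G_i$ is a torus, and all differences of eigenvalues of $\beta$ have the same valuation. In Theorem \ref{main} the fields $E_i$ may be wildly ramified and the parameter may be non-trivial on $\mathrm{SU}_2$.

\subsection{Methodology}

As in \cite{Blo12,Tam18,BHS18}, we work in a larger classical group with two compact subgroups $J_y$ and $J_z$, attached to adjacent vertices in the building of the centralizer of $\beta$. Each gives a Hecke parameter. The two parameters determine the reducibility points of the two self-dual members of an inertial class, but only as an unordered pair. To separate them one needs a further sign.

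We obtain this sign in Section \ref{sec:red} by pairing a $J_y$-type with a $J_z$-type in the induced representation. The pairing is a sum of just two terms. It involves the beta-extensions only through a signature character and the phase of a finite Fourier transform. In Section \ref{sec:amend} we show that both are governed by a lattice in one Hermitian or skew-Hermitian space over $E_i$, whose determinant is easy to compute. No root space decomposition is used, which is why wild ramification causes no difficulty.

\subsection{Remarks related to the literature}

\begin{enumerate}[(i)]
\item The closest earlier result is that of Blondel, Henniart and Stevens \cite{BHS18}. For symplectic groups they determine $\Jord(\pi)$ for every $\pi$, up to an unramified twist in each block, with twisting characters expressed as signatures of permutations. Lust and Stevens \cite{LS20} treat depth zero representations of classical groups, with the same ambiguity. We take the overall strategy, the normalization of beta-extensions and the signature characters from these papers and from \cite{Blo12,Tam18}.

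\item Exact answers were obtained with covers in several special cases. Blondel and Tam \cite{BT21} treat ramified unitary groups when $F[\beta]$ is a tame field extension of degree $n$, ramified over the fixed field of its involution. Simple supercuspidal representations of symplectic groups are treated in \cite{BHS23}, and epipelagic representations of classical groups in \cite{Tam26}. The appearance of a quadratic Gauss sum in the missing sign is due to these works.

\item For representations arising from Yu's construction there are other methods. Oi \cite{Oi26} studies toral supercuspidal packets through the twisted character relation, under stronger conditions on $p$. Cotner and Feng \cite{CF26} compute the restriction to inertia of the Fargues--Scholze parameter, and the whole parameter for certain non-singular representations. Their results apply to general tame groups. For classical groups, Theorem \ref{main} also covers the wild representations and always gives the whole parameter.

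\item In the tame setting, related quadratic twists, including spinor norms, occur in \cite{DS18,FKS23}, and a reduction of Hecke algebras to depth zero is proved in \cite{AFMO}. Compatible families of beta-extensions are constructed by a quadratic twist in \cite{SY26}. Our discriminant resembles the one in Waldspurger's formulas for transfer factors \cite{Wal01}.

\item We do not treat $p=2$ or quaternionic forms. We also do not compute the character of the component group that labels $\pi$ inside its packet.
\end{enumerate}

\section{Classical groups}

\subsection{Notations}

For a local field $K$ we write $\oo_K$, $\pp_K$, $\kk_K$ for the ring of integers, its maximal ideal and the residue field. An additive character of $K$ has \emph{level one} if it is trivial on $\pp_K$ but not on $\oo_K$. We fix such a character $\psi_\bullet$ of $\Fo$ and put $\psi=\psi_\bullet\circ\tr_{F/\Fo}$. Forms are linear in the second variable, $X^*$ is the adjoint of $X$, and $\UU(\cdot)$ always denotes a full isometry group.

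We write $\sgn$ for the quadratic character of the multiplicative group of a finite field, and $\jac{\cdot}{\cdot}$ for the Jacobi symbol. Representations of compact groups carry invariant inner products. The \emph{compression} of an operator to a subspace is its restriction followed by the orthogonal projection onto that subspace.

\subsection{Strata and lattice sequences}\label{sec:strata}

Let $[\Lambda,-,0,\beta]$ be a skew semisimple stratum in $\End_F(V)$, possibly null, with splitting $V=\bigoplus_{i\in I}V_i$ \cite[Section 2]{Ste08}. Thus $\beta^*=-\beta$, and the components $\beta_i$ have distinct irreducible minimal polynomials. Put $E_i=F[\beta_i]$ and $n_i=\dim_{E_i}V_i$. If $G$ is symplectic and $\beta$ is invertible, we follow \cite{BHS18} and add to $I$ an index with $V_i=0$, $\beta_i=0$, $E_i=F$.

Until Section \ref{sec:endo} we fix $i\in I$. We write $E=E_i$, $\kk=\kk_E$, $q=\#\kk$, and $\val$ for the normalized valuation of $E$. The adjoint involution induces an involution $x\mapsto\bar x$ of $E$, with fixed field $\Eo$. There are three cases:
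\begin{itemize}
\item[(U)] $E/\Eo$ is quadratic unramified;
\item[(R)] $E/\Eo$ is quadratic ramified;
\item[(T)] $E=\Eo$, that is, $F=\Fo$ and $\beta_i=0$.
\end{itemize}
Choose $\delta\in E_\bullet^\times$ such that $\psi_E=\psi\circ\tr_\delta$ has level one, where $\tr_\delta(x)=\tr_{E/F}(\delta x)$. This is possible because $E/\Eo$ is tame. Let $h_i$ be the $E$-valued $\epsilon$-Hermitian form on $V_i$ with $h|_{V_i}=\tr_\delta\circ h_i$, and put $G_i=\UU(V_i,h_i)$. The forms $h$ and $h_i$ give the same duality $L^\#=\{v:h_i(v,L)\subset\pp_E\}$ on $\oo_E$-lattices.

Choose a uniformizer $\varpi$ of $E$, with $\bar\varpi=-\varpi$ in case (R) and $\bar\varpi=\varpi$ otherwise. Put $a_y=1$, except that in case (U) with $\epsilon=-1$ we take for $a_y$ a unit with $\bar a_y=-a_y$. Put $a_z=a_y\varpi$ and, for $w\in\{y,z\}$,
$$t_w=\tfrac12\val(a_w),\qquad \epsilon_w=\epsilon a_w/\bar a_w\in\{\pm1\}.$$

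We regard $\Lambda$ as a function on $\mathbb R$ with $\Lambda(r)^\#=\Lambda((-r)+)$, scaled so that $\Lambda_i=\Lambda\cap V_i$ satisfies $\varpi\Lambda_i(r)=\Lambda_i(r+1)$. The \emph{residual spaces} are
$$\sV^w=\sV^w_i=\Lambda_i(t_w)/\Lambda_i(t_w+),$$
with the non-degenerate $\epsilon_w$-Hermitian form $(\cdot,\cdot)$ induced by $a_w^{-1}h_i$. In case (U) we have $\epsilon_y=\epsilon_z=1$. In cases (R) and (T) the forms are bilinear, and we call $w$ \emph{orthogonal} if $\epsilon_w=1$ and \emph{symplectic} if $\epsilon_w=-1$. In case (R) there is one vertex of each kind. In case (T) both have the type of $G$.

We assume that the stratum underlies a cuspidal type: the connected centralizer of $\beta$ has compact centre, and $\Lambda$ defines a maximal parahoric subgroup of it \cite[Definition 4.3]{MS14}. Then, for every $i$, the function $\Lambda_i$ jumps only in $\frac12\mathbb Z$, and no residual space is a split quadratic plane.

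\subsection{Lattices of higher ranks}\label{sec:higher}

Fix $m\geq1$, let $W_\pm$ be copies of $E^m$, and put $W=W_+\oplus V\oplus W_-$. We extend $h_i$, and hence $h$, by making $W_\pm$ isotropic and orthogonal to $V$, with $h_i(x_-,x'_+)=\sum_k\bar x_kx'_k$. We let $\beta$ act on $W_\pm$ as $\beta_i$, and denote by $B$ its centralizer in $\End_F(W)$. Let $P=MU$ be the stabilizer of $W_+$ in $G_W=\UU(W)$, where $M=\GL_F(W_+)\times G$, and let $U^-$ be opposite to $U$. An element $g\in\GL_F(W_+)$ acts on $W_-$ as $(g^\dagger)^{-1}$, where $\dagger$ is the adjoint for the form $\tr_\delta(\sum_k\bar x_kx'_k)$ on $E^m$.

For $t\in\mathbb Q$ we have the self-dual lattice sequence
$$\fM^t(r)=(\pp_E^{\lceil r-t\rceil})^m\oplus\Lambda(r)\oplus(\pp_E^{\lceil r+t\rceil})^m,$$
and we write $\fM^w=\fM^{t_w}$. Let $s_w\in G_W\cap B$ be the identity on $V$ and satisfy
$$s_w(x_+)=(a_wx)_-,\qquad s_w(x_-)=(\epsilon\bar a_w^{-1}x)_+.$$
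It stabilizes $\fM^w$. In $\GL_F(W_+)\subset M$ we have
\begin{equation}\label{eq:s}
s_w^2=\epsilon_w,\qquad s_ys_z=\epsilon_y\varpi,\qquad s_wgs_w^{-1}=\sigma_w(g):=a_w^{-1}(g^\dagger)^{-1}a_w.
\end{equation}
So $\sigma_y$ and $\sigma_z$ are involutions, and $\sigma_y\sigma_z$ is conjugation by $\varpi$.

The residual space at $t_w$ of the $i$-th component of $\fM^w$ is $\sW^w=\kk^m\oplus\sV^w\oplus\kk^m$. If $e_1,\dots,e_m$ is the standard basis of the first summand and $e'_k=s_we_k$, then $(e_k,e'_k)=\epsilon$. All other residual spaces of $\fM^w$ are those of $\Lambda$.

\section{Representations}

\subsection{Cuspidal types for classical groups}\label{sec:types}

The stratum defines compact open subgroups $H^1\subset J^1\subset J$ of $G$, with
$$J/J^1\cong\prod_{j\in I}\UU(\sV^y_j)\times\UU(\sV^z_j).$$
For orthogonal groups, our $J$ is the group $J^+$ of \cite{Ste08}. Let $\theta$ be a skew semisimple character of $H^1$ and $\eta$ the irreducible representation of $J^1$ containing it. A \emph{beta-extension} is an extension of $\eta$ to $J$ whose restriction to a pro-$p$ Sylow subgroup is intertwined by the centralizer of $\beta$. These exist and form a torsor under the characters of $J/J^1$ of order prime to $p$ \cite[Corollary 3.11, Theorem 4.1]{Ste08}. Since $\dim\eta$ is a power of $p$, exactly one of them has determinant of $p$-power order. We call it $\kappa$.

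A \emph{cuspidal type} is a representation $\lambda=\kappa\otimes\tau$ of $J$, where $\tau=\boxtimes_j\tau_j$ and $\tau_j=\tau_j^y\boxtimes\tau_j^z$ is irreducible and cuspidal. Here cuspidal means that $\tau_j^w$ has no non-zero vector fixed by the unipotent radical of the stabilizer of a non-zero totally isotropic subspace.

For connected groups, the supercuspidal representations are exactly those compactly induced from cuspidal types \cite[Corollary 6.19, Theorem 7.14]{Ste08}, \cite{MS14}. We only use that every supercuspidal representation contains a cuspidal type, and contains each one at most once. This follows for $\mathrm O(V)$ too, because restriction to $\mathrm{SO}(V)$ is multiplicity free. We fix a supercuspidal representation $\pi$ containing $\lambda$.

\subsection{Maximal types for GL}\label{sec:GL}

The character $\theta$ is the restriction of a unique self-dual semisimple character for $\GL_F(V)$. Let $\Theta_i$ be the endo-class of the $i$-th component of the latter. The $\Theta_i$ are pairwise distinct (\cite[Section 9]{KSS21}; see also \cite[Section 2]{BHS18}).

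The element $\beta_i$ and the lattice chain $(\pp_E^k)^m$ define subgroups
$$\tilde H^1\subset\tilde J^1\subset\tilde J=\GL_m(\oo_E)\tilde J^1\subset\tilde{\mathbf J}=\langle\varpi\rangle\tilde J$$
of $\GL_F(W_+)$. Let $\tilde\theta$ be the \emph{square} of the transfer of the $i$-th component to $\tilde H^1$. It is a simple character for $2\beta_i$, and we denote its endo-class by $\Theta_i^2$. Let $\tilde\eta$ be the irreducible representation of $\tilde J^1$ containing $\tilde\theta$. As $q$ is odd, every character of $\GL_m(\kk)$ factors through the determinant. Hence every extension of $\tilde\eta$ to $\tilde J$ is a beta-extension \cite[(5.2.2)]{BK93}, and exactly one, $\tilde\kappa$, has determinant of $p$-power order. Note that $\tilde\kappa(-1)=1$.

The involution $\sigma_w$ fixes $\tilde\theta$, so $\tilde\kappa\circ\sigma_w\cong\tilde\kappa$. Since $\dim\tilde\kappa$ is odd, there is a unique operator $S_w$ with
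$$S_w\tilde\kappa(g)S_w^{-1}=\tilde\kappa(\sigma_wg),\qquad S_w^2=1,\qquad\tr S_w>0.$$
We extend $\tilde\kappa$ to a representation $\bkappa$ of $\tilde{\mathbf J}$ by
\begin{equation}\label{eq:bkappa}
\bkappa(\varpi)=S_yS_z.
\end{equation}
The operator $S_y$ intertwines $\bkappa$ with $\bkappa\circ\sigma_y$. If $\varpi\in F$, or if $\tilde\kappa$ is a character, then $\bkappa(\varpi)=1$.

A depth zero supercuspidal representation $\rho$ of $\GL_m(E)$ is induced from a representation $\brho$ of $E^\times\GL_m(\oo_E)$, which we view as a representation of $\tilde{\mathbf J}/\tilde J^1$. Put
$$\tilde\pi_i(\rho)=\cInd_{\tilde{\mathbf J}}^{\GL_F(W_+)}(\bkappa\otimes\brho).$$
This is a bijection onto the supercuspidal representations containing $\tilde\theta$ (\cite[Chapter 6]{BK93}, \cite[Chapter 3]{BH14}). If $\rho$ is self-dual relative to $E/\Eo$, then $\bkappa\otimes\brho$ is $\sigma_y$-stable, so $\tilde\pi_i(\rho)$ is self-dual. In case (U), Green's parametrization of cuspidal representations shows that a self-dual $\rho$ has $m$ odd.

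The next lemma is known in the setting of \cite{BT21}.

\begin{lem}\label{lem:odd}
In cases {\rm(R)} and {\rm(T)} we have $\tilde J^1=\tilde H^1$.
\end{lem}

\begin{proof}
This is clear if $E=F$, so we assume that $E\neq F$ and we are in case (R). The rings defining these groups are matrix rings over those for $m=1$, so we take $m=1$. Let $\mathfrak A\subset\End_F(E)$ be the order of the chain $(\pp_E^k)$, with radical $\mathfrak P$. Take a defining sequence $[\mathfrak A,-,r_j,\gamma_j]$ for $\beta_i=\gamma_0$ \cite[(2.4.2)]{BK93}. By \cite{Ste01} we may assume that $\gamma_j^\dagger=-\gamma_j$, and choose tame corestrictions commuting with $\dagger$. By the definitions in \cite[(3.1)]{BK93}, it suffices to show that $\val(\beta_i)$ and the $r_j$ with $j\geq1$ are odd. The first is odd because $\bar\beta_i=-\beta_i$.

Let $\gamma=\gamma_j$ and $r=r_j$, and let $\mathbf s$ be the tame corestriction for $\gamma$. The element $c=\mathbf s(\beta_i-\gamma)$ is skew, and has valuation exactly $-r$ because the derived stratum is equivalent to a simple one. For $x\in\pp_E^k$ we have
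$$[\gamma,x]=-[\beta_i-\gamma,x]\in\mathfrak P^{k-r}.$$
As $k_0(\gamma,\mathfrak A)<-r$, we can write $x=x_0+x_1$, with $x_0$ commuting with $\gamma$ and $x_1\in\mathfrak P^{k+1}$ \cite[(1.4)]{BK93}. Applying $\mathbf s$, which kills $[\gamma,x]$, gives $[c,x_0]\in\mathfrak P^{k-r+1}$. Hence $[c,x]\in\mathfrak P^{k-r+1}$.

So $c$ induces a module endomorphism of the graded ring $\bigoplus_k\pp_E^k/\pp_E^{k+1}$. Therefore $c\equiv c'\bmod\mathfrak P^{1-r}$ for some $c'\in E$ of valuation $-r$. Then $\bar c'\equiv-c'\bmod\pp_E^{1-r}$, which forces $r$ to be odd.
\end{proof}

\subsection{Covering pairs}

The skew semisimple stratum $[\fM^w,-,0,\beta]$ defines lattices $\fH_w^1\subset\fJ_w^1$ in the radical of the hereditary order of $\fM^w$, and subgroups $H_w^1\subset J_w^1\subset J_w$ of $G_W$. Let $\mathfrak b_w$ be the intersection of that order with $B$, and put $J_M=\tilde J\times J$.

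The group $\sG_w=J_w/J_w^1$ is obtained from $J/J^1$ by replacing the factor $\UU(\sV^w)$ by $\UU(\sW^w)$. We have $J_w\cap P=J_M(J_w\cap U)$. Its image in $\sG_w$ is the stabilizer $\sP_w=\sM\sU_w$ of the span of the $e_k$, where $\sM=\GL_m(\kk)\times J/J^1$. The following proposition collects what we need from the theory of types.

\begin{prop}\label{prop:known}
Let $w\in\{y,z\}$.
\begin{enumerate}[(i)]
\item The lattices $\fH_w^1$ and $\fJ_w^1$ are $*$-stable $\mathfrak b_w$-bimodules. Both meet $B$ in the radical of $\mathfrak b_w$, and $\fJ_w^1\fJ_w^1\subset\fH_w^1$. Their blocks in $\End_F(V)$ and $\End_F(W_+)$ are the lattices defining $H^1,J^1$ and $\tilde H^1,\tilde J^1$. The map $1+X\mapsto X$ identifies $\cV_w=J_w^1/H_w^1$ with the skew part of $\fJ_w^1/\fH_w^1$.

\item An element $X\in\End_F(W)$ lies in $\fH_w^1+B$ if and only if $\psi(\tr([\beta,Z]X))=1$ for all $Z\in\fJ_w^1$.

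\item The groups $H_w^1$ and $J_w^1$ have Iwahori decompositions. There is a skew semisimple character $\theta_w$ of $H_w^1$ which is trivial on $H_w^1\cap U$ and $H_w^1\cap U^-$ and equals $\tilde\theta\boxtimes\theta$ on $H_w^1\cap M$. For $x=1+X$ and $x'=1+X'$ in $J_w^1$,
$$\langle x,x'\rangle:=\theta_w(xx'x^{-1}x'^{-1})=\psi(\tr([\beta,X]X')).$$
This is a non-degenerate $J_w$-invariant alternating pairing on $\cV_w$.

\item Let $\eta_w$ be the irreducible representation of $J_w^1$ containing $\theta_w$. Every element of $G_W\cap B$ intertwines $\eta_w$, with a one-dimensional intertwining space. The same holds for $M\cap B$ and $\tilde\eta\boxtimes\eta$.

\item Let $\kappa_w$ be the beta-extension of $\eta_w$ with determinant of $p$-power order, and let $\rho'$ be an $s_w$-stable irreducible cuspidal representation of $\sM$. There is a representation $\lambda'$ of $J_M$, the product of a maximal simple type and a cuspidal type, such that
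$$\Hom_{J_w}\big(\kappa_w\otimes\Ind_{\sP_w}^{\sG_w}\rho',\Pi\big)\cong\Hom_{J_M}(\lambda',\Pi_U)$$
for every smooth representation $\Pi$ of $G_W$, with Jacquet module $\Pi_U$.
\end{enumerate}
\end{prop}

\begin{proof}
For (i), (iii) and (iv), see \cite[Chapters 3 and 5]{BK93}, \cite[Section 3]{Ste05}, \cite[Sections 3 and 5]{Ste08} and \cite{MS14}. The exact sequence of \cite[(3.1.16)]{BK93} and \cite[Lemma 3.17]{Ste05} says that $[\beta,\fJ_w^1]$ is the annihilator of $\fH_w^1+B$ for the pairing $\psi(\tr(XY))$. This is (ii).

For (v), the decomposition of $W$ is exactly subordinate to $[\fM^{1/6},-,0,\beta]$. The sequence $\fM^{1/6}$ defines the subgroups $\sP_y$ of $\sG_y$ and $s_z\sP_zs_z^{-1}$ of $\sG_z$. By the compatibility of beta-extensions \cite[Lemmas 4.3 and 6.1, Proposition 6.3, proof of Proposition 7.1]{Ste08}, the representation of $G_W$ compactly induced from $\kappa_w\otimes\Ind\rho'$ is also compactly induced from the pair $(J_P,\lambda_P)$ constructed there. Moreover $\lambda'=\lambda_P|_{J_M}$ has the stated form. This pair is a cover of $(J_M,\lambda')$ \cite[Theorem 5.3]{MS14}, so \cite[Theorem 7.9]{BK98} gives the isomorphism. For orthogonal groups, we apply the last two results to the constituents of the restriction of $\lambda_P$ to $J_P\cap\mathrm{SO}(W)$, and then take $J_M$-invariants on both sides.
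\end{proof}

\subsection{Jacquet functor of beta-extensions}

Let $\cU$ and $\cU^-$ be the images of $J_w^1\cap U$ and $J_w^1\cap U^-$ in $\cV_w$. They are totally isotropic and dual to each other. Let $\cL_0$ be the space of $(J_w^1\cap U)$-fixed vectors in $\eta_w$. It carries $\tilde\eta\boxtimes\eta$, and $\eta_w$ is induced from the representation $\eta_P$ of $H_w^1(J_w^1\cap P)$ on $\cL_0$. Thus the space of $\eta_w$ is the orthogonal sum
\begin{equation}\label{eq:model}
\bigoplus_{x\in\cU^-}\eta_w(x)\cL_0=\mathbb C[\cU^-]\otimes\cL_0.
\end{equation}
Let $\mu_w$ be the signature of the action of $\sM$ on $\cU^-$, or equivalently on $\cU$. Part (i) below is the comparison of beta-extensions used in \cite{Blo12,BHS18,Tam18}.

\begin{lem}\label{lem:jacquet}
\begin{enumerate}[(i)]
\item Under $\kappa_w$, the group $J_w\cap U$ acts trivially on $\cL_0$, and $J_M$ acts by $(\tilde\kappa\boxtimes\kappa)\otimes\mu_w$.
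\item There is $\alpha_w\in\mathbb C$ with $|\alpha_w|=1$ such that, in the model \eqref{eq:model},
$$\kappa_w(s_w)=\alpha_w(\#\cU)^{-1/2}\,\mathcal F\otimes(S_w\otimes1),\qquad\mathcal F[x]=\sum_{x'\in\cU^-}\langle s_wxs_w^{-1},x'\rangle[x'].$$
The compression of $\kappa_w(s_w)$ to $\cL_0$ is $\alpha_w(\#\cU)^{-1/2}S_w\otimes1$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Let $K_M$ be a pro-$p$ Sylow subgroup of $J_M$, so that $K=K_M(J_w\cap U)J_w^1$ is one of $J_w$. Let $g\in M\cap B$. It intertwines $\tilde\eta\boxtimes\eta$, and hence $\eta_P$, by the Iwahori decomposition. Since $\eta_w$ is induced from $\eta_P$, a non-zero intertwining operator $\phi$ for $\eta_P$ is the compression of an intertwining operator $\Phi$ for $\eta_w$. Now $\Phi$ is unique up to a scalar and $g$ intertwines $\kappa_w|_K$. So $\Phi$ intertwines $\kappa_w|_K$, and $\phi$ intertwines the representation of $K\cap P$ on $\cL_0$.

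The action of $J_w\cap U$ on $\cL_0$ commutes with that of $J_w^1\cap M$, so it is a character. This character is intertwined by $\varpi\in\GL_F(W_+)$, which conjugates $J_w\cap U$ into $J_w^1\cap U$. Hence it is trivial.

The first paragraph also shows that the representation $\kappa_0$ of $J_M$ on $\cL_0$ is a product of beta-extensions. In \eqref{eq:model}, $J_M$ acts by the tensor product of a permutation representation and $\kappa_0$. Both dimensions are odd, so $\det\kappa_w|_{J_M}=\det(\kappa_0\otimes\mu_w)^{\#\cU}$. Thus $\det(\kappa_0\otimes\mu_w)$ has $p$-power order, and $\kappa_0\otimes\mu_w\cong\tilde\kappa\boxtimes\kappa$.

(ii) The operator $\kappa_w(s_w)$ maps $\cL_0$ onto the $\cU^-$-fixed vectors. So $\kappa_w(s_w)l=\sum_{x'}\eta_w(x')Al$ for $l\in\cL_0$, where $A$ is the compression. By Schur's lemma $A$ is a multiple of $S_w\otimes1$, and by unitarity the scalar has absolute value $(\#\cU)^{-1/2}$. Applying $\eta_w(s_wxs_w^{-1})$ gives the formula on $\eta_w(x)l$.
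\end{proof}

\section{Reducibility}\label{sec:red}

In this section $\rho$ is a self-dual depth zero supercuspidal representation of $\GL_m(E)$.

\subsection{Finite reductive quotients}

The representation $\rho_w=(\brho|_{\GL_m(\oo_E)}\boxtimes\tau)\otimes\mu_w$ of $\sM$ is cuspidal and $s_w$-stable. By cuspidality, only the double cosets $\sP_w$ and $\sP_ws_w\sU_w$ contribute to the $\sU_w$-fixed vectors of the induced representation. Hence
$$\Ind_{\sP_w}^{\sG_w}\rho_w=R_w^+\oplus R_w^-,$$
where $R_w^\pm$ are irreducible and inequivalent, and the $\sU_w$-fixed vectors of each form a copy of $\rho_w$. We label them so that
$$q_w=\dim R_w^-/\dim R_w^+\geq1.$$
Let $\varphi^\pm(g)$ be the compression of $R_w^\pm(g)$ to $\rho_w$. It vanishes outside $\sP_w\sqcup\sP_ws_w\sU_w$.

\begin{lem}\label{lem:finite}
There is a unitary operator $\Omega_w$ on the space of $\rho_w$ such that $\varphi^\pm(s_w)=\pm(\#\sU_w)^{-1/2}q_w^{\pm1/2}\Omega_w$.
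\end{lem}

\begin{proof}
Let $\Omega_w$ be a unitary operator implementing conjugation by $s_w$ on $\rho_w$, with $\Omega_w^2=\rho_w(s_w^2)$. By Schur's lemma $\varphi^\pm(s_w)=b^\pm\Omega_w$. The scalars $b^\pm$ are real, because $\varphi^\pm(s_w)$ has adjoint $\varphi^\pm(s_w^{-1})=\varphi^\pm(s_w)\rho_w(s_w^{-2})$. Schur orthogonality for $\varphi^+$ and $\varphi^-$ gives
$$1+\#\sU_w\,b^+b^-=0,\qquad 1+\#\sU_w\,(b^\pm)^2=\frac{\dim R_w^++\dim R_w^-}{\dim R_w^\pm}.$$
It remains to choose the sign of $\Omega_w$ so that $b^+>0$.
\end{proof}

Put $\blambda_M=(\bkappa\otimes\brho)\boxtimes\lambda$, a unitary representation of $\mathbf J_M=\tilde{\mathbf J}\times J$ on a space $\cL$. The representations $\Sigma_w^\pm=\kappa_w\otimes R_w^\pm$ of $J_w$ are irreducible and inequivalent. By Lemma \ref{lem:jacquet}, each contains $\cL=\cL_0\otimes\rho_w$ as a $J_M$-subspace fixed by $J_w\cap U$. The compression of $\Sigma_w^\pm(s_w)$ to $\cL$ is
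\begin{equation}\label{eq:A}
A_w^\pm=\pm(\#\cU\,\#\sU_w)^{-1/2}q_w^{\pm1/2}\bOmega_w,\qquad\bOmega_w=\alpha_w(S_w\otimes1)\otimes\Omega_w.
\end{equation}
Taking adjoints as in the last proof gives $\bOmega_w^2=\blambda_M(s_w^2)$. Since $\blambda_M$ is $s_y$-stable and irreducible on $J_M$, the rule $s_y\mapsto\bOmega_y$ extends it to the group $\mathbf J_M\langle s_y\rangle$, which contains $s_z$. The value of this extension at $s_z$ is a multiple of $\bOmega_z$ with the same square. So there is a sign $\omega=\pm1$ with $\bOmega_y\bOmega_z=\omega\blambda_M(s_ys_z)$. By \eqref{eq:s} and \eqref{eq:bkappa}, this means that
\begin{equation}\label{eq:omega}
\alpha_y\alpha_z\,\Omega_y\Omega_z=\omega\,\brho(\epsilon_y\varpi),
\end{equation}
where $\brho(\epsilon_y\varpi)$ is a scalar.

\subsection{Points of reducibility}

The following proposition refines the formula of \cite[Section 3.2]{Blo12} by identifying the sign.

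\begin{prop}\label{prop:red}
We have
$$r(\tilde\pi_i(\rho),\pi)=\frac{|\log_qq_y+\omega\log_qq_z|}{2m}.$$
\end{prop}

\begin{proof}
For $s\in\mathbb C$, put $\pi_s=\tilde\pi_i(\rho)|\det|^s\boxtimes\pi$, and let $I(s)$ be its normalized induction to $G_W$. We view $\cL$ as a subspace of the unitary representation $\pi_0$. We use three standard facts, for which see \cite{MT02} in the case of full orthogonal groups. The normalized Jacquet module of $I(s)$ has composition factors $\pi_s$ and $\pi_{-s}$. Every irreducible subquotient of $I(s)$ has non-zero Jacquet module. Finally, $I(s)$ and $I(-s)$ have the same composition factors.

\emph{Step 1: multiplicity one.} For $v$ in $\Sigma=\Sigma_w^\pm$, let $f_{s,v}\in I(s)$ be supported in $PJ_w$, with
$$f_{s,v}(gk)=\Delta_P^{1/2}(g)\pi_s(g)\,\mathrm{pr}_{\cL}(\Sigma(k)v),\qquad g\in P,\ k\in J_w.$$
Here $\Delta_P$ is the modulus character. This embeds $\Sigma$ in $I(s)$. Now apply Proposition \ref{prop:known}(v) with $\rho'=\rho_w$. The type $\lambda'$ occurs at most once in $\pi_0$. It follows that it occurs exactly once, that $\Sigma_w^+$ and $\Sigma_w^-$ each occur exactly once in $I(s)$, and that every irreducible subquotient of $I(s)$ contains at least one of them.

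\emph{Step 2: a pairing.} Integration over $P\backslash G_W$ gives an invariant sesquilinear pairing of $I(s)$ with $I(-\bar s)$. For signs $j,k$, let $l\in\cL\subset\Sigma_y^j$ and $l'\in\cL\subset\Sigma_z^k$. Let $C^{jk}(s)(l,l')$ be the pairing of
$$f=f_{s,l}\qquad\text{and}\qquad f'=f_{-\bar s,\,\Sigma_z^k(s_z)l'}.$$
By Step 1, the $J_y$-map $\Sigma_y^j\to I(s)$ and the $J_z$-map $I(s)\to\Sigma_z^k$ are unique up to scalars. So the vanishing of the form $C^{jk}(s)$ depends only on the isomorphism class of $I(s)$.

By the support of $\varphi^\pm$ and by \eqref{eq:model}, the compression of $\Sigma_w^\pm(g)$ to $\cL$ vanishes unless $g$ lies in
$$(J_w\cap P)(H_w^1\cap U^-)\ \sqcup\ (J_w\cap P)s_w(J_w\cap U).$$
Therefore $f$ and $f'$ are supported on the left $P$-translates of the following sets, where they take the indicated values:
\begin{align*}
f&=l\ \text{ on }H_y^1\cap U^-,& f&=A_y^jl\ \text{ on }s_y(J_y\cap U),\\
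f'&=A_z^kl'\ \text{ on }J_z\cap U^-,& f'&=l'\ \text{ on }s_z^{-1}(H_z^1\cap U).
\end{align*}

No coset $Pg$ meets both a set in the left column and a set in the right column. Indeed, suppose that $Pu^-=Ps_yu$, with $u^-$ in $H_y^1\cap U^-$ or $J_z\cap U^-$, and $u$ in $J_y\cap U$ or $H_z^1\cap U$. Then $(u^-)^{-1}W_+=u^{-1}W_-$. So the block $W_+\to W_-$ of $(u^-)^{-1}$ and the block $W_-\to W_+$ of $u^{-1}$ are mutually inverse. But the first maps $\oo_E^m$ into $(\pp_E)^m$ and the second maps $\oo_E^m$ into itself. As both maps are $F$-linear, comparing volumes gives a contradiction.

The integral thus has two terms, one for each column. Since $s_z^{-1}=(s_ys_z)^{-1}s_y$ and $|\det(s_ys_z|_{W_+})|=q^{-m}$, we get
$$C^{jk}(s)(l,l')=c_1\,(l\,|\,A_z^kl')+c_2\,q^{ms}\big(\blambda_M(s_ys_z)^{-1}A_y^jl\,\big|\,l'\big),$$
where $(\cdot|\cdot)$ is the inner product on $\cL$, and $c_1,c_2>0$ do not depend on $s,j,k$. Now use \eqref{eq:A} and $\blambda_M(s_ys_z)^{-1}\bOmega_y=\omega\bOmega_z^{-1}$. We find a constant $c>0$ such that
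\begin{equation}\label{eq:zero}
C^{jk}(s)=0\iff q^{ms}=-c\,\omega\,jk\,q_y^{-j/2}q_z^{k/2}.
\end{equation}

\emph{Step 3: the zeros are the reducibility points.} The values in \eqref{eq:zero} form the set
$$\mathcal R=c\,\omega\,\{(q_yq_z)^{\pm1/2},\ -(q_y/q_z)^{\pm1/2}\}.$$
If $I(s)$ has a proper non-zero subrepresentation, then by Step 1 it contains some $\Sigma_y^j$ and omits some $\Sigma_z^k$. So $C^{jk}(s)=0$ and $q^{ms}\in\mathcal R$. Conversely, suppose that $C^{jk}(s)=0$ and $I(s)$ is irreducible. Then $I(s)\cong I(-s)$, so $C^{jk}(-s)=0$, and \eqref{eq:zero} gives $q^{ms}=\pm1$.

Hence, when $q^{ms}\neq\pm1$, the representation $I(s)$ is reducible if and only if $q^{ms}\in\mathcal R$. In particular $\mathcal R$ is stable under inversion. Comparing its largest and smallest absolute values gives $c=1$. The proposition follows by taking $s$ real and positive.
\end{proof}

\subsection{Depth zero}\label{sec:zero}

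Suppose in this subsection that $\beta=0$. Then $E=F$, $\mu_w=1$ and $\alpha_w=1$.

In case (U), or when $m>1$, the answer is known from Lusztig's work, in the form given in \cite{LS20}. The irreducible polynomial attached to $\brho$ has multiplicity $k_w(k_w+1)/2$, for some integer $k_w\geq0$, in the characteristic polynomial of the semisimple class attached to $\tau^w$. One has $q_w=q^{m(k_w+1/2)}$. So the two self-dual members of the inertial class of $\rho$ have reducibility points $(k_y+k_z+1)/2$ and $|k_y-k_z|/2$. Exactly one of these is an integer, and the two representations have opposite parities. Since every summand of $\tilde\phi_\pi$ has the parity of $\tilde\phi_\pi$, this determines their contribution to $\Jord(\pi)$.

There remain cases (R) and (T) with $m=1$, where parity does not decide. Here $\rho$ is a character with $\rho^2=1$ on $\oo_E^\times$. For $v\in\sV^w$ and $t\in\kk^\times$, put $g_{v,t}(x)=x-t^{-1}(v,x)v$. Define
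$$c_w=(\#\sU_w)^{-1/2}\sum_{(v,t)}\rho(t)\,\frac{\tr\tau^w(g_{v,t})}{\dim\tau^w}.$$
If $w$ is symplectic, the sum is over all pairs and $\#\sU_w=q\,\#\sV^w$. If $w$ is orthogonal, it is over the pairs with $(v,v)=2t$, and $\#\sU_w=\#\sV^w$. So only the character values of $\tau^w$ at transvections or reflections occur.

\begin{prop}
We have $|c_w|=q_w^{1/2}-q_w^{-1/2}$. If $c_yc_z\neq0$, then $\rho(\epsilon\varpi)c_yc_z$ is real and has sign $\omega$.
\end{prop}

If $c_yc_z=0$ then some $q_w$ equals $1$, and $\omega$ plays no role in Proposition \ref{prop:red}. So $r(\rho,\pi)$ is determined in all cases.

\begin{proof}
The operator $\Omega_w$ is a scalar. The product of $\varphi^+(s_w)$ with its adjoint is the average of $\varphi^+$ over $\sU_w^-=s_w\sU_ws_w^{-1}$. By Lemma \ref{lem:finite}, this says that $q_w=\sum_{u\in\sU_w^-}\varphi^+(u)$. The elements of $\sU_w^-$ are given by
$$ue_1=e_1+v-\epsilon te_1',\qquad ux=x-\epsilon(v,x)e_1'\quad(x\in\sV^w),\qquad ue_1'=e_1',$$
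where $v\in\sV^w$ and $t\in\kk$, with $(v,v)=2t$ if $w$ is orthogonal. If $t=0$, then $\varphi^+(u)=0$ unless $u=1$. If $t\neq0$, then $u\in\sU_w\,((-\epsilon t)^{-1},g_{v,t})\,s_w\sU_w$, as one sees by applying $u$ to $e_1$ and to $x-t^{-1}(v,x)e_1$. Taking normalized traces, we get
$$q_w=1+\rho(-\epsilon)\,c_w\,q_w^{1/2}\Omega_w.$$
This proves the first claim. With \eqref{eq:omega} it gives $\omega\rho(\epsilon\varpi)c_yc_z=\prod_w(q_w^{1/2}-q_w^{-1/2})$, which proves the second.
\end{proof}

\section{Amending}\label{sec:amend}

\subsection{Amending characters}

We return to a general $\beta$. Put
$$d=n-n_i,\qquad Q(X)=\frac{\det(X-\beta\,|\,V)}{(X-\beta_i)^{n_i}}\in E[X],$$
and define classes in $E^\times/\{x\bar x:x\in E^\times\}$ by
$$D=2^d\,Q(\beta_i)\,\frac{\det(h)}{\det(\delta h_i)},\qquad D_w=a_w^dD.$$
Here $\det(h)$ and $\det(\delta h_i)$ are Gram determinants on $V$ over $F$ and on $V_i$ over $E$. In case (T) the integer $d$ is even, because every other $E_j$ has even degree. Let
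$$\fg=q^{-1/2}\sum_{x\in\kk}\psi_E(x^2),\qquad\text{so that}\quad\fg^2=\sgn(-1).$$

Suppose that $w$ is orthogonal and $v\in\sV^w$ is anisotropic. The reflection $r_v$ lifts to an involution $\hat r_v\in J$, equal to $-1$ on the $E$-line spanned by a lift of $v$ and to $1$ on its orthogonal complement in $V$. Let $\varsigma_w$ be the sign of the odd integer $\tr\kappa(\hat r_v)$. It is independent of $v$ by Lemma \ref{lem:phase} below.

\begin{defn}\label{def:amend}
The character $\nu_i=\nu^y\boxtimes\nu^z$ of $\UU(\sV^y)\times\UU(\sV^z)$ is defined as follows.
\begin{itemize}
\item In case (U), $\nu^w=(\sgn^1\circ\det)^{d+\val(D_w)}$, where $\sgn^1$ is the quadratic character of the group of elements of norm $1$ in $\kk/\kk_{\Eo}$.
\item If $w$ is symplectic, $\nu^w=1$.
\item If $w$ is orthogonal, $\nu^w(r_v)=\varsigma_w\sgn((v,v))^d$ for every reflection $r_v$. This is a product of powers of the determinant and the spinor norm character.
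\end{itemize}
The tamely ramified character $\tilde\nu_i$ of $E^\times$ is defined as follows.
\begin{itemize}
\item In case (U), $\tilde\nu_i(x)=(-1)^{d\val(x)}$.
\item In case (R), $\tilde\nu_i=\sgn^d$ on $\oo_E^\times$ and $\tilde\nu_i(\varpi)=\sgn_{E/\Eo}(D_w)\,\fg^d$. Here $w$ is the symplectic vertex, for which $D_w\in E_\bullet^\times$, and $\sgn_{E/\Eo}$ is the norm residue character.
\item In case (T), $\tilde\nu_i=1$ if $G$ is orthogonal. If $G$ is symplectic, $\tilde\nu_i(x)$ is the Hilbert symbol $(x,(-1)^{d/2}D)_F$.
\end{itemize}
\end{defn}

In all cases $\tilde\nu_i(x\bar x)=1$, so twisting by $\tilde\nu_i$ preserves self-duality.

\subsection{An auxiliary Hermitian space}

By Proposition \ref{prop:known}(i), the quotient $\fJ_w^1/\fH_w^1$ is the sum of its blocks. Let $\cX_w$ be its block in $\Hom_F(V,E)$, where $E$ is the first coordinate line of $W_+$. This is a $\kk$-vector space, and we put $d_w=\dim_\kk\cX_w$. Then
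$$\cU=\cX_w^m\oplus\cY,$$
where $\cY$ is the skew part of the block in $\Hom_F(W_-,W_+)$. The map $Y\mapsto Ys_w$ identifies this last block with $\tilde\cV=\tilde J^1/\tilde H^1$. When $\epsilon_w=1$, it identifies $\cY$ with the fixed space $\tilde\cV^{\sigma_w}$. In cases (R) and (T) we have $\cY=\tilde\cV=0$ by Lemma \ref{lem:odd}.

Extend $h$ to an $\epsilon$-Hermitian form $h_E$ on $V_E=E\otimes_FV$. The map $u\mapsto X_u=h_E(u,\cdot)$ identifies $V_E$ with $\Hom_F(V,E)$. Let $\beta_i$ act on $V_E$ as a scalar and $\beta$ as $1\otimes\beta$, and put
$$b(u,u')=2h_E(u,(\beta_i-\beta)u').$$
This form is $(-\epsilon)$-Hermitian, and its radical corresponds to $\Hom_F(V,E)\cap B$. Let $\mathcal Z$ be the quotient of $V_E$ by the radical.

\begin{lem}\label{lem:space}
\begin{enumerate}[(i)]
\item The space $(\mathcal Z,b)$ has dimension $d$ and determinant $D$.
\item The image $L$ of $\fJ_w^1\cap\Hom_F(V,E)$ in $\mathcal Z$ is an orthogonal sum $L_0\oplus L_1$, where $a_wb$ is unimodular on $L_0$ and $\varpi^{-1}a_wb$ is unimodular on $L_1$. Moreover $\cX_w=L_0/\pp_EL_0$.
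\item If $x,x'\in\cX_w\subset\cU$ come from $u,u'\in L$, then $\langle x,s_wx's_w^{-1}\rangle=\psi_E(a_wb(u',u))$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) The operator $\beta_i-\beta$ is semisimple and skew, so $V_E$ is the orthogonal sum of its kernel and its image. The kernel is the summand of $E\otimes_FV_i$ belonging to the diagonal factor $E$ of $E\otimes_FE$. Multiplication identifies it with $(V_i,\delta h_i)$. On the image, $h_E$ therefore has determinant $\det(h)/\det(\delta h_i)$, and $\beta_i-\beta$ has determinant $Q(\beta_i)$.

(iii) We have $[\beta,X_u]=X_{u''}$ with $u''=(\beta-\beta_i)u$, and $[\beta,X_u^*]=X_{u''}^*$. For $v,v'\in V$,
$$h(v,X_{u''}^*s_wX_{u'}v')=\tr_\delta\big(a_w\,h_E(v,u'')\,h_E(u',v')\big).$$
Summing over dual bases of $V$ gives, for all $u,u'\in V_E$,
\begin{equation}\label{eq:trace}
\tr([\beta,X_u^*]s_wX_{u'})=\tr_\delta(a_wh_E(u',u''))=-\tfrac12\tr_\delta(a_wb(u',u)).
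\end{equation}
The classes $x$ and $s_wx's_w^{-1}$ are represented by $X_u-X_u^*$ and $s_wX_{u'}-(s_wX_{u'})^*$. The trace in Proposition \ref{prop:known}(iii) then has two non-zero terms, namely the negative of \eqref{eq:trace} and its conjugate. This proves (iii).

(ii) Let $L'\subset L$ be the image of $\fH_w^1\cap\Hom_F(V,E)$. By Proposition \ref{prop:known}(i), we have $\pp_EL\subset L'$ and $\cX_w=L/L'$. Apply Proposition \ref{prop:known}(ii) to $s_wX_{u'}$. Only the block of $\fJ_w^1$ consisting of the $X_u^*$ pairs with this element, so \eqref{eq:trace} gives
$$L'=\{u'\in\mathcal Z:\ a_wb(u',L)\subset\pp_E\}.$$
The inclusions $\pp_EL\subset L'\subset L$ now show that a Jordan splitting of $L$ has only the two stated components, and that $L'=\pp_EL_0\oplus L_1$.
\end{proof}

Thus $a_wb$ induces a non-degenerate $(-\epsilon_w)$-Hermitian form on $\cX_w$. If $w$ is symplectic this form is symmetric, and we put
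$$\fg_w=q^{-d_w/2}\sum_{u\in\cX_w}\psi_E(a_wb(u,u)).$$

\begin{cor}\label{cor:space}
\begin{enumerate}[(i)]
\item We have $d_w\equiv d+\val(D_w)\bmod2$. If $w$ is orthogonal, then $d_w$ is even.
\item In case (R), if $w$ is the symplectic vertex, then $d_w\equiv d\bmod2$ and $\fg_w=\tilde\nu_i(\varpi)$.
\item In case (T) with $G$ symplectic, $d_y\equiv d_z\bmod 2$, $\tilde\nu_i=\sgn^{d_y}$ on $\oo_E^\times$, and $\fg_y\fg_z=\tilde\nu_i(-\varpi)$.
\end{enumerate}
\end{cor}

\begin{proof}
(i) The determinant of $a_wb$ on $L$ has valuation $d-d_w$. If $w$ is orthogonal, the form on $\cX_w$ is alternating.

(ii) The reduction of $\varpi^{-1}a_wb$ on $L_1$ is alternating. So $L_1$ has even rank $2k$, and the determinant of $a_wb$ on $L_1$ is $\varpi^{2k}$ times a unit with square residue. This is $(-1)^k$ modulo norms. Hence
$$\fg_w=\sgn(\det a_wb|_{L_0})\,\fg^{d-2k}=\sgn_{E/\Eo}(D_w)\sgn(-1)^k\fg^{d-2k}=\tilde\nu_i(\varpi).$$

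(iii) Diagonalize $b$ with entries $u_1,\dots,u_k,\varpi^{-1}u_{k+1},\dots,\varpi^{-1}u_d$, where the $u_j$ are units. By Springer's theorem on residue forms, $\cX_y$ and $\cX_z$ are Witt equivalent to the diagonal forms with entries $u_1,\dots,u_k$ and $u_{k+1},\dots,u_d$. So $d_y\equiv d_z\equiv k$ and $\fg_y\fg_z=\sgn(u)$, where $u=(-1)^{d/2}\prod_ju_j$. On the other hand $\tilde\nu_i=(\,\cdot\,,u\varpi^{k-d})_F$, and $(-\varpi,\varpi)_F=1$.
\end{proof}

\subsection{The signature}

\begin{lem}\label{lem:sign}
Assume in case {\rm(U)} that $m$ is odd. Then $\mu_w$ is trivial on $\UU(\sV^w)$ and equals $(\sgn\circ\det)^{d_w}$ on $\GL_m(\kk)$.
\end{lem}

\begin{proof}
A linear automorphism $g$ of a vector space over a finite field of odd order has signature $\sgn(\det g)$.

The group $\UU(\sV^w)$ acts trivially on $\cY$, and by isometries of $a_wb$ on $\cX_w$. In case (U) these isometries have determinant of norm $1$, which is a square in $\kk$. If $w$ is orthogonal they have determinant $1$. If $w$ is symplectic, $\UU(\sV^w)$ has no quadratic character. This proves the first claim.

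The signature of $\GL_m(\kk)$ on $\cX_w^m$ is $(\sgn\circ\det)^{d_w}$. It remains to show, in case (U), that $\mathrm{diag}(t,1,\dots,1)$ has signature $1$ on $\cY$ for $t\in\kk^\times$. Write $\tilde\cV$ as the space of $m\times m$ matrices over the $\kk$-bimodule $\cE$ obtained for $m=1$, and identify $\cY$ with $\tilde\cV^{\sigma_w}$. The off-diagonal entries of the first row give $m-1$ copies of one representation, an even number. So only the corner $\cE^{\sigma_w}$ matters, where the action is $Z\mapsto tZ\bar t$.

Decompose $\cE=\bigoplus_\gamma\cE_\gamma$, where $\gamma\in\mathrm{Gal}(\kk/\kk_F)$ and $Zx=\gamma(x)Z$ on $\cE_\gamma$. Since $\sigma_w(xZ)=\sigma_w(Z)\bar x$, the involution $\sigma_w$ exchanges $\cE_\gamma$ and $\cE_{\gamma^{-1}}$. The element $t$ acts on $\cE_\gamma$ as the scalar $t\gamma(\bar t)$, which is a square in $\kk$.

If $\gamma^2\neq1$, the fixed part of $\cE_\gamma\oplus\cE_{\gamma^{-1}}$ is isomorphic to $\cE_\gamma$. If $\gamma$ has order $2$, it is $x\mapsto\bar x$, so $\sigma_w$ is $\kk$-linear on $\cE_\gamma$ and the fixed part is a $\kk$-space. In both cases the signature is $1$.

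Finally, $\cE_1^{\sigma_w}$ is a $\kk_{\Eo}$-space of dimension $\dim_\kk\cE_1$, on which $t$ acts as a scalar. It is enough to show that this dimension is even. Now $\cE_1$ is the subspace of $\cE$ fixed under conjugation by the roots of unity in $E$ of order prime to $p$. So the alternating pairing defined by $\tilde\theta$ is non-degenerate on $\cE_1$. By Proposition \ref{prop:known}(iii) it satisfies $\langle xZ,Z'\rangle=\langle Z,xZ'\rangle$ there, for $x\in\kk$. It is therefore the composite of $\psi_E$ with a non-degenerate alternating $\kk$-bilinear form, and $\dim_\kk\cE_1$ is even.
\end{proof}

\subsection{The phase}

\begin{lem}\label{lem:phase}
\begin{enumerate}[(i)]
\item If $\epsilon_w=1$, then $\alpha_w=\jac{-1}{q^{md_w/2}\dim\tilde\eta}$.
\item If $w$ is orthogonal and $\sV^w\neq0$, then $\varsigma_w=\sgn(-1)^{d_w/2}$.
\item If $w$ is symplectic, then $\alpha_w=(\sgn(-2)^{d_w}\fg_w)^m$.
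\end{enumerate}
\end{lem}

\begin{proof}
We begin with a standard computation. Let $g\in J_w$ have order dividing $4$. Then $\det\kappa_w(g)=1$. The lines $\mathbb C\eta_w(x)$, for $x\in\cV_w$, form a direct sum decomposition of $\End(\eta_w)$, and conjugation by $\kappa_w(g)$ permutes them. On a fixed line it acts by a value of $\theta_w$ of order dividing $4$, hence trivially. So
\begin{equation}\label{eq:abs}
|\tr\kappa_w(g)|^2=\#\cV_w^g.
\end{equation}
If $g^2=1$, the determinant condition gives $\tr\kappa_w(g)\equiv\dim\kappa_w\bmod4$. Hence
\begin{equation}\label{eq:inv}
\text{the sign of }\tr\kappa_w(g)\text{ is }\jac{-1}{[\cV_w:\cV_w^g]^{1/2}}.
\end{equation}
The same holds for $\kappa$ and $\cV=J^1/H^1$.

(i) Here $s_w^2=1$. By invariance of the pairing, $\langle s_wxs_w^{-1},x\rangle$ equals its inverse, so it is $1$. Thus $\tr\mathcal F>0$ in Lemma \ref{lem:jacquet}(ii). As $\tr S_w>0$, it follows that $\alpha_w$ is the sign of $\tr\kappa_w(s_w)$. The element $s_w$ exchanges $\cU$ and $\cU^-$ and fixes $\cV$, so
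$$[\cV_w:\cV_w^{s_w}]=\#\cU\cdot[\tilde\cV:\tilde\cV^{\sigma_w}]=q^{md_w}\,\#\tilde\cV.$$
Now apply \eqref{eq:inv}.

(ii) Let $\ell$ be the $E$-line on which $\hat r_v=-1$. The $(-1)$-eigenspace of $\hat r_v$ on $\cV$ is isomorphic to the block of $\fJ_w^1/\fH_w^1$ in $\Hom_F(\ell^\perp,\ell)$, where $\ell^\perp$ is taken in $V$. The $E$-isomorphism sending the lift of $v$ to the first basis vector of $W_+$ lies in $\mathfrak b_w$, as does its inverse. Hence the block in $\Hom_F(V,\ell)$ is isomorphic to $\cX_w$, and the block in $\End_F(\ell)$ is zero by Lemma \ref{lem:odd}. So the eigenspace has order $q^{d_w}$, and \eqref{eq:inv} applies.

(iii) Here $S_w=1$, $\cU=\cX_w^m$, and $s_w^2$ acts as $-1$ on $\cU\oplus\cU^-$. Put $N=\#\cU$ and $T=\alpha_wN^{-1/2}\mathcal F$, so that $\kappa_w(s_w)=T\otimes1$. Then $T^4=1$ and $\det T=1$, and $|\tr T|=|\tr T^2|=1$ by \eqref{eq:abs}.

The trace conditions force three of the fourth roots of unity to have a common multiplicity $k$ as eigenvalues of $T$. The remaining one, $\zeta$, has multiplicity $k\pm1$, where $N=4k\pm1$. The determinant condition gives $\zeta=(-1)^k$. Hence
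$$\tr T=\pm(-1)^k=\jac{-2}{N}=\sgn(-2)^{md_w}.$$
On the other hand, Lemma \ref{lem:space}(iii) gives
$$\tr\mathcal F=\sum_{x\in\cU}\langle x^{-1},s_wxs_w^{-1}\rangle=N^{1/2}\,\fg_w^{-m}.$$
Comparing the two formulas proves (iii).
\end{proof}

\subsection{The process of amending}

Let $\pi_i$ be the depth zero supercuspidal representation of $G_i$ compactly induced from the inflation of $\tau_i\otimes\nu_i$ to the stabilizer of $\Lambda_i$.

\begin{thm}\label{thm:red}
For every self-dual depth zero supercuspidal representation $\rho$ of $\GL_m(E)$, we have $r(\tilde\pi_i(\rho\tilde\nu_i),\pi)=r(\rho,\pi_i)$.
\end{thm}

\begin{proof}
Extend $\nu^w$ to a character of $\UU(\sW^w)$ by the formulas of Definition \ref{def:amend}, with $\varsigma_w=\sgn(-1)^{d_w/2}$ when $w$ is orthogonal. This is an extension by Lemma \ref{lem:phase}(ii). We claim that
\begin{align}
\nu^w\mu_w&=\tilde\nu_i\circ\det\quad\text{on }\GL_m(\kk),\label{eq:one}\\
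\alpha_y\nu^y(s_y)\cdot\alpha_z\nu^z(s_z)&=\tilde\nu_i(\epsilon_y\varpi)^m.\label{eq:two}
\end{align}
We use Corollary \ref{cor:space} and Lemmas \ref{lem:sign} and \ref{lem:phase}.

In case (U), an element $g\in\GL_m(\kk)$ has determinant $\det g/\overline{\det g}$ on $\sW^w$. So $\nu^w(g)=\sgn(\det g)^{d_w}$, which gives \eqref{eq:one}. Write $q=q_\bullet^2$. Since $s_w$ has determinant $(-1)^m$ and $\sgn^1(-1)=-\jac{-1}{q_\bullet}$, we have
$$\alpha_w\nu^w(s_w)=(-1)^{md_w}\jac{-1}{\dim\tilde\eta}.$$
As $d_y+d_z\equiv d\bmod2$, this gives \eqref{eq:two}.

If $w$ is orthogonal, then $g\in\GL_m(\kk)$ has determinant $1$ and spinor norm $\det g$ on $\sW^w$. So $\nu^w\mu_w=(\sgn\circ\det)^d$, which is \eqref{eq:one}. The element $s_w$ is the product of the reflections in the $m$ vectors $v=e_k-e'_k$, and $(v,v)=-2\epsilon$. Since $\alpha_w=\varsigma_w^m$, we get
$$\alpha_w\nu^w(s_w)=\sgn(-2\epsilon)^{dm}.$$
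If $w$ is symplectic, then $\nu^w=1$, and \eqref{eq:one} follows from Corollary \ref{cor:space}(ii),(iii). Moreover
$$\alpha_w\nu^w(s_w)=(\sgn(-2)^{d_w}\fg_w)^m.$$
The left side of \eqref{eq:two} is therefore $(\sgn(\epsilon)^d\tilde\nu_i(\varpi))^m$ in case (R). In case (T) it is $1$ if $G$ is orthogonal, and $\tilde\nu_i(-\varpi)^m$ if $G$ is symplectic. Since $\epsilon_y=\epsilon$ in these cases, the claim is proved.

We now apply Section \ref{sec:red} twice: to $\pi$ and $\rho\tilde\nu_i$, and to $\pi_i$ and $\rho$. In the second application the base field is $E$ and the stratum is null, and we mark the resulting objects with a superscript $\circ$. By \eqref{eq:one} and Lemma \ref{lem:sign}, $\rho_w$ is the exterior product of $\rho_w^\circ\otimes\nu^w$, on $\GL_m(\kk)\times\UU(\sV^w)$, with a representation of the remaining factors of $\sM$. These remaining factors are direct factors of $\sG_w$. So we can label the constituents in such a way that the $\UU(\sW^w)$-factor of $R_w^\pm$ is that of $R_w^{\circ\pm}$ twisted by $\nu^w$. Hence
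$$q_w=q_w^\circ,\qquad\Omega_w=\nu^w(s_w)\,\Omega_w^\circ\otimes1.$$
The two instances of \eqref{eq:omega} read
$$\alpha_y\alpha_z\Omega_y\Omega_z=\omega\,\tilde\nu_i(\epsilon_y\varpi)^m\brho(\epsilon_y\varpi),\qquad\Omega_y^\circ\Omega_z^\circ=\omega^\circ\brho(\epsilon_y\varpi).$$
By \eqref{eq:two} we get $\omega=\omega^\circ$. The theorem follows from Proposition \ref{prop:red}.
\end{proof}

\section{Endoscopic classification}\label{sec:endo}

\subsection{Jordan blocks}

Theorem \ref{thm:red} did not use Theorem \ref{moeglin}. We use it now to see that we have found all the Jordan blocks.

\begin{thm}\label{thm:jord}
For every supercuspidal representation $\pi$ of $G$,
$$\Jord(\pi)=\bigsqcup_{i\in I}\big\{(\tilde\pi_i(\rho\tilde\nu_i),a):\ (\rho,a)\in\Jord(\pi_i)\big\}.$$
\end{thm}

\begin{proof}
The representations occurring in $\Jord(\pi_i)$ have depth zero \cite{LS20}. So the right side is defined, and is contained in the left side by Theorem \ref{thm:red}. The listed pairs are distinct, because each $\tilde\pi_i$ is injective and the endo-classes $\Theta_i^2$ are distinct.

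Let $\hat n_i$ be the analogue of $\hat n$ for $G_i$. It equals $n_i$ in cases (U) and (R). There is at most one index in case (T). There is one whenever $\hat n\neq n$, and for it $\hat n_i-n_i=\hat n-n$. By Theorem \ref{moeglin} for the groups $G_i$, the sum of $a\deg\tilde\pi$ over the right side is therefore
$$\sum_{i\in I}[E_i:F]\,\hat n_i=\hat n.$$
By Theorem \ref{moeglin} for $G$, there are no other Jordan blocks.
\end{proof}

In particular, the supercuspidal members of a given packet are exactly those whose types make the right side equal to the set of Jordan blocks of its parameter.

By the ramification theorem of Bushnell and Henniart \cite[Chapter 6]{BH14}, an endo-class $\Theta$ corresponds to a $\mathcal W_F$-orbit of irreducible representations of the wild inertia group $\mathcal P_F$. Let $\Phi(\Theta)$ be the direct sum of this orbit. It has dimension $\deg\Theta$, and the parameter of a supercuspidal representation of endo-class $\Theta$ restricts to a multiple of it. Theorem \ref{thm:jord} thus gives the following, which for symplectic groups is proved in \cite{BHS18}.

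\begin{cor}
We have $\tilde\phi_\pi|_{\mathcal P_F}\cong\bigoplus_{i\in I}\Phi(\Theta_i^2)^{\oplus\hat n_i}$.
\end{cor}

\subsection{Base change for unitary groups}

Suppose that $G$ is unitary and all $n_i=1$. Then $\pi_i$ is a character of the norm one subgroup of $E_i^\times$, and its only Jordan block is $(x\mapsto\pi_i(x/\bar x),1)$.

\begin{cor}\label{cor:toral}
In this situation, with no condition on the ramification of $F/\Fo$ or $E_i/F$, the base change of $\pi$ is parabolically induced from $\boxtimes_{i\in I}\tilde\pi_i(\xi_i)$, where
$$\xi_i(x)=\tilde\nu_i(x)\cdot(\tau_i\nu_i)(x/\bar x).$$
\end{cor}

We check this against \cite{Tam18}. There $\epsilon=1$, all extensions are unramified, and $\det(h)$ is a unit. We can take $\delta=1$ and $\varpi\in\Fo$, so that $\bkappa(\varpi)=1$. The form $h_i$ has Gram determinant $x_i\in\{1,\varpi\}$. If $\ell$ is the common level, then $\val Q(\beta_i)=-\ell(n-1)$.

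We have $d=n-1$, so $\tilde\nu_i$ is trivial for odd $n$ and unramified quadratic for even $n$. The non-zero residual space is the one with $a_w=x_i$, and Definition \ref{def:amend} gives
$$\nu_i(x/\bar x)=\sgn(x)^{(n-1)(\ell+1)+n\val(x_i)},\qquad x\in\oo_{E_i}^\times.$$
For $x_i=1$ this is non-trivial exactly when $n$ and $\ell$ are both even. For $x_i=\varpi$ it is non-trivial exactly when $\ell$ is even or $n$ is odd. Since $n\equiv\#I\bmod2$, these are Tam's amending characters $\tilde\nu^y_{i,x,\tilde\xi}$.

\end{document}
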